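\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{The Stuck--Zimmer conjecture without local spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Machado and Yifrach recently proved the Stuck--Zimmer conjecture for
irreducible lattices in higher rank semisimple Lie groups, and for
irreducible actions of products with an $\SL_2(\mathbb R)$ factor.
We give an elementary proof of both results. It does not need the
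$\SL_2(\mathbb R)$ factor.

Local spectral gap is replaced by an estimate that is weaker by one
logarithm and follows from the pigeonhole principle for a random walk
on a tree. For products, the proof uses no arithmeticity, no
sum-product theorem and no intermediate factor theorem.
\end{abstract}

\section{Introduction}

In this article we show that, for an ergodic action of a product of
simple Lie groups, discrete stabilizers with dense projections are
lattices. We begin with two consequences. The first is the theorem of
Machado and Yifrach \cite[Theorem~1]{MY}.

\begin{theorem}[Actions of irreducible lattices]\label{thm:lattice}
Let $\Gamma$ be an irreducible lattice in a connected semisimple real
Lie group $G$ of real rank at least two, with finite center and
without compact factors. In any ergodic probability preserving action
of $\Gamma$ on a standard probability space, almost every stabilizer
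is central or of finite index.
\end{theorem}

The second is proved in \cite[Theorem~2]{MY} when some factor is
isogenous to $\SL_2(\mathbb R)$.

\begin{theorem}[Irreducible actions of products]\label{thm:product}
Let $G$ be a connected semisimple real Lie group with finite center
and at least two simple factors, none of them compact. Suppose that
$G$ acts on a standard probability space $(X,\mu)$, preserving $\mu$,
and that each simple factor acts ergodically. Unless $\mu$ is carried
by a fixed point, almost every stabilizer is central or a lattice.
\end{theorem}

\begin{remark}
Simple groups of higher rank are covered by \cite{SZ}, so
Theorem~\ref{thm:product} gives the remaining cases of the
Stuck--Zimmer conjecture for irreducible actions.
\end{remark}

\subsection{Historical background}
Margulis proved his normal subgroup theorem by playing amenability
against property~$(T)$, with a separate argument for products of rank
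one groups \cite[Chapter~IV]{Margulis}. Stuck and Zimmer \cite{SZ}
passed from normal subgroups to stabilizers when $G$ has
property~$(T)$. Following Bader and Shalom \cite{BS}, Creutz
\cite{Creutz} and Hartman and Tamuz \cite{HT} reduced this assumption
to one factor. Without property~$(T)$, Bader, Gelander and Levit
\cite{BGL} treated strongly irreducible actions, and Dogon, Glasner,
Gorfine, Hanany and Levit \cite{DGGHL} treated non-uniform lattices.
A new proof for simple groups is given in \cite{GMSY}.
\smallbreak

The closest work to ours is \cite{MY}. There,
Theorem~\ref{thm:lattice} rests on Margulis' arithmeticity theorem,
the co-amenability theorem of \cite{HT}, an irreducibility result
from \cite{BGL}, and the local spectral gap theorem of Boutonnet,
Ioana and Salehi Golsefidy \cite{BISG}. The last of these depends on
the Bourgain--Gamburd method and a discretized product theorem.

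We use none of these four results. Apart from textbook facts, the
proofs of Theorems~\ref{thm:lattice} and~\ref{thm:product} quote two
statements.
\begin{itemize}
\item Every dense subgroup of a connected semisimple real Lie group
contains a dense free subgroup of rank two (Breuillard and Gelander
\cite[Theorem~1.1]{BG}).
\item Theorem~\ref{thm:lattice} holds when $G$ is simple \cite{SZ}.
This classical case is also quoted in \cite{MY}, and it plays no role
for products.
\end{itemize}

\subsection{A criterion from dense projections}
Both theorems come from the following statement.

\begin{theorem}[Rigidity of stabilizers with dense projections]
\label{thm:criterion}
Let $G$ be a product of at least two connected, noncompact,
center-free simple real Lie groups, and let
$G\curvearrowright(X,\mu)$ be an ergodic probability preserving
action on a standard probability space. If almost every stabilizer
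$G_x$ is discrete and projects densely to every proper subproduct,
then almost every $G_x$ is a lattice.
\end{theorem}

Here is the idea. Suppose that a function on a simple factor $H$ is
moved by at most $\sigma$ under a suitable finite subset of the
projected stabilizer. A random walk of length $k$ then typically moves
it by $O(\sigma\sqrt k)$, and two such walks end exponentially close
to each other. This controls the oscillation of the function at scale
$e^{-k}$ by $\sigma\sqrt k$, where local spectral gap would give
$\sigma$. The constants are uniform only on part of $X$, but the
estimate lets us spread that part by $k$ steps of a random walk on
$G$, at a price linear in $k$. For a function that has already been
averaged $n$ times we take $k=n/R$, and the prices add up to $O(1/R)$.
It follows that the action is strongly ergodic. A short martingale
argument shows that the orbits are Liouville, and the two properties
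together force transitivity.

\subsection{Organisation of the paper}
Section~\ref{sec:criterion} proves Theorem~\ref{thm:criterion}.
Section~\ref{sec:main} checks its hypotheses in the settings of
Theorems~\ref{thm:lattice} and~\ref{thm:product}. It ends with a short
proof of the criterion \cite[Theorem~3]{MY}, which is not used
elsewhere. We do not prove local spectral gap for any group.

\subsection{Acknowledgement of sources}
From \cite{MY} we take the identity \eqref{eq:stab}, the idea of
translating by one factor to reach the set where the constants are
uniform, the commutator argument of Lemma~\ref{lem:separation}, and
the reduction in Section~\ref{sec:irreducible}. Differentiating an
almost invariant vector along one factor is Margulis' idea; see also
\cite[Section~3]{BGL}. Inequality \eqref{eq:markov} is Ball's Markov
type inequality \cite{Ball}, which was applied to groups in
\cite{ANP}. The use of a non-discrete free group inside a bounded set
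goes back to Carri\`ere and Ghys \cite{CG}, and pigeonholing words to
find small elements appears in \cite{BISG,MY}. Changing scale by
commutators is the Solovay--Kitaev method \cite{DN}; for
polylogarithmic spectral gaps in compact groups, see Varj\'u
\cite{Varju}. The summation by parts in Proposition~\ref{prop:strong}
is a discrete paraproduct estimate. Lemma~\ref{lem:liouville} is a
form of the amenability half of \cite{SZ,BS,HT}, and the conflict
between amenability and strong ergodicity is classical \cite{Schmidt}.

\section{The dense projection criterion}\label{sec:criterion}

Throughout this section $G$ and $(X,\mu)$ are as in
Theorem~\ref{thm:criterion}. The letter $H$ denotes a simple factor,
$H'$ the product of the other factors, and $L$ any nontrivial
subproduct. We write $g_L$ for the component of $g$ in $L$.

Give each Lie algebra $\mathfrak h$ a Euclidean norm $|\cdot|$ coming
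from a Cartan involution, scaled so that $|[E,E']|=1$ for some unit
vectors $E,E'$. View $L$ as a matrix group through $\Ad$, with the
Hilbert--Schmidt norm $\|\cdot\|$. This norm is submultiplicative, and
$\|g^{-1}\|=\|g\|\ge\sqrt3$.

All functions are bounded and Borel, with values in a
finite-dimensional Euclidean space. The constants $C_0,c_0>0$ depend
only on $G$. Other constants may depend on further data, but never on
the function or on the dimension of its target. Constants may change
from line to line.
\smallbreak

Let $m_H$ be the convolution square of the probability measure
proportional to $\|h\|^{-K}dh$, where $K$ is so large that
$\int\|h\|\,dm_H<\infty$. Let $m_L$ be the product of these measures
over the factors of $L$, and let $\rho_L$ be its density. For $g$ in a
compact set, $\rho_L(hg)$ and each of its derivatives in $g$ are
bounded by a constant times $\rho_L(h)$. Indeed, this is clear for
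$\|h\|^{-K}$ and passes to convolutions and products. Define
\[
 P_Lf(x):=\int_Lf(gx)\,dm_L(g),\qquad V_Lf:=P_L|f|^2-|P_Lf|^2.
\]
The operators $P_L$ commute on $L^2(X)$ and satisfy $0\le P_L\le1$.
Put $P:=P_G$, $V:=V_G$ and
\[
 \cE(f):=\int_XVf\,d\mu=\|f\|_2^2-\|Pf\|_2^2
 =\frac12\iint|f(gx)-f(x)|^2\,d\mu(x)\,dm_G^{*2}(g).
\]

When $H$ is fixed, $\nabla f(x)$ is the linear map
$Y\mapsto\frac d{dt}\big|_{t=0}f(\exp(tY)x)$ on $\mathfrak h$. For $g$
in a compact set $Q\subset L$ we have
\begin{equation}\label{eq:smooth}
 |P_Lf(gx)-P_Lf(x)|^2\le C_QV_Lf(x),\qquad
 |\nabla^jP_Lf(gx)|^2\le C_QV_Lf(x),
\end{equation}
the second for $H\subset L$ and $j=1,2,3$. To see this, write
$P_Lf(gx)=\int f(hx)\rho_L(hg^{-1})\,dh$. Each quantity to be
estimated is the $m_L$-integral of $f(hx)$ against a bounded kernel of
mean zero, so Cauchy--Schwarz applies.

\subsection{Small elements in a dense projection}

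For a continuous function $F$ on $L$ and $u\in L$, put
\[
 \ell(u):=\|F(\,\cdot\,u)-F\|_{L^2(m_L)}.
\]
Right translations by elements of a compact set $Q$ are uniformly
bounded on $L^2(m_L)$. Hence
\begin{equation}\label{eq:length}
 \ell(uv)\le\ell(u)+C_Q\ell(v),\qquad \ell(u^{-1})\le C_Q\ell(u)
 \qquad(u\in Q,\ v\in L).
\end{equation}
The first lemma finds an exponentially small element for which $\ell$
is of order $\sqrt n$. The square root is essential.

\begin{lemma}[Pigeonhole on a tree]\label{lem:pigeon}
Let $\Delta<L$ be dense. There are a finite set $S\subset\Delta$ and
$\alpha,C,n_0>0$ such that, for every $F$ and $n\ge n_0$, some word
$u$ of length at most $2n$ in $S^{\pm1}$ satisfies
\[
 0<\|u-1\|\le e^{-\alpha n},\qquad
 \ell(u)\le C\sqrt n\,\max_{s\in S}\ell(s).
\]
\end{lemma}

\begin{proof}
By \cite{BG}, $\Delta$ contains a dense free group of rank two. Its
commutator subgroup is dense and has an infinite free basis. By
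\cite{BG} again, finitely many elements of this basis generate a dense
subgroup $\Delta_0$. Multiplying the remaining ones by suitable
elements of $\Delta_0$, we obtain a free basis that is dense in $L$.

Fix a nonempty, relatively compact open set $O\subset L$. By
compactness of $\overline O$, this basis has a finite subset $S$ such
that each $g\in O$ satisfies $gs\in O$ for at least three $s\in S$.
Join $g$ to $gs$ whenever both lie in $O$ and $s\in S$. The result is
a forest whose degrees are bounded and at least three. Let $(g_n)$ be
the simple random walk on it. For a vertex $y$ in the tree of $g_0$,
each step multiplies the expectation of
$2^{-\operatorname{dist}(g_n,y)/2}$ by at most
$\theta:=\frac13\sqrt2+\frac23\frac1{\sqrt2}<1$. Thus
\begin{equation}\label{eq:atoms}
 \mathbb P(g_n=y\mid g_0)\le\theta^n.
\end{equation}

Give $g_0$ the law proportional to $\deg(g)\,dg$ on $O$. The walk is
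then stationary and reversible, so its transition operator $A$ is a
self-adjoint contraction and $1-A^n\le n(1-A)$. Put
$\Phi(g):=F(\,\cdot\,g)\in L^2(m_L)$ and $\sigma:=\max_S\ell$. Then
\begin{equation}\label{eq:markov}
 \mathbb E\|\Phi(g_n)-\Phi(g_0)\|^2=2\langle(1-A^n)\Phi,\Phi\rangle
 \le n\,\mathbb E\|\Phi(g_1)-\Phi(g_0)\|^2\le Cn\sigma^2.
\end{equation}
So for some starting point $g_0$, the inequality
$\|\Phi(g_n)-\Phi(g_0)\|^2\le2Cn\sigma^2$ has probability at least
$1/2$. By \eqref{eq:atoms}, at least $\theta^{-n}/2$ endpoints satisfy
it. They all lie in $O$, so two of them, $y\ne y'$, are at distance
$O(\theta^{n/\dim L})$ in $L$. Take $u:=y^{-1}y'$ and note that
$\ell(u)\le C\|\Phi(y')-\Phi(y)\|$.
\end{proof}

Discreteness in the product keeps this element from being too small.
The next lemma is the case of \cite[Lemma~5]{MY} that we need.

\begin{lemma}[Separation of words]\label{lem:separation}
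Let $\Gamma<H\times H'$ be discrete with dense projections, and let
$S\subset\Gamma$ be finite. There is $\beta>0$ such that, for large
$n$, every word $\gamma$ of length at most $n$ in $S^{\pm1}$ with
$\gamma_H\ne1$ satisfies $\|\gamma_H-1\|\ge e^{-\beta n}$.
\end{lemma}

\begin{proof}
Both components of $\gamma$ have norm at most $e^{an}$, where $a>0$
depends on $S$. Apply Lemma~\ref{lem:pigeon} in $H'$ with $F=0$ and
lift the word to $\Gamma$. For a constant $b$ and all large $n$, this
gives $\xi\in\Gamma\setminus\{1\}$ with
$\|\xi_{H'}-1\|\le e^{-3an}$ and $\|\xi_H\|\le e^{bn}$. By
discreteness, $\xi_H\ne1$.

By density, there is a finite set $T\subset\Gamma$ such that the
conjugations by $t_H$, $t\in T$, have the same linear span as the
conjugations by all of $H$, as operators on
$\operatorname{End}(\mathfrak h)$. Since $H$ is simple and
center-free, $\gamma_H$ does not centralize the conjugacy class of
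$\xi_H$. So $[\gamma,t\xi t^{-1}]\ne1$ for some $t\in T$. Now
\[
 \|[x,y]-1\|\le2\|x-1\|\,\|y-1\|\,\|x^{-1}\|\,\|y^{-1}\|.
\]
The $H'$-component of our commutator is therefore within $Ce^{-an}$ of
$1$, and its $H$-component is within
$Ce^{(a+2b)n}\|\gamma_H-1\|$ of $1$. By discreteness, the latter
quantity is bounded below for large $n$.
\end{proof}

Conjugations and commutators now reach every direction and every
scale. From here on, $\eta>0$ is smaller than a suitable constant
depending only on $G$.

\begin{proposition}[Approximation at logarithmic cost]\label{prop:log}
Let $\Gamma<H\times H'$ be discrete with dense projections, and fix
$\eta$. There are a finite set $S\subset\Gamma$ and $C>0$ with the
following property. For every continuous $F$ on $H$ and every
$Y\in\mathfrak h$ with $0<|Y|\le\eta$, there is $Y'\in\mathfrak h$
such that
\[
 |Y'-Y|\le\eta|Y|,\qquad
 \ell(\exp Y')^2\le C\log(1/|Y|)\,\max_{\gamma\in S}\ell(\gamma_H)^2.
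\]
\end{proposition}

\begin{proof}
We enlarge $S$ finitely many times, independently of $F$; this does
not spoil inequalities already obtained. Put
$\sigma:=\max_{\gamma\in S}\ell(\gamma_H)$ and
\[
 c(s):=\sigma+\min\{\ell(\exp Z):e^{-s}/2\le|Z|\le2e^{-s}\}.
\]
Say that $Y'$ \emph{approximates} $Y$ if $|Y'-Y|\le\eta|Y|$.
\smallbreak

\emph{Directions.} For $Z\ne0$, the closed additive group generated by
$\Ad(\Gamma_H)Z$ contains the connected set $\Ad(H)Z$. Its identity
component is a nonzero ideal, hence all of $\mathfrak h$. So each pair
with $|Y|=1$ and $1/2\le|Z|\le2$ satisfies
$|Y-\sum_j\pm\Ad(h_j)Z|<\eta/2$ for some finite sum with
$h_j\in\Gamma_H$. By compactness, finitely many sums serve all such
pairs. Put lifts of their $h_j$ in $S$. We have
\[
 \prod_jh_j\exp(\pm Z)h_j^{-1}
 =\exp\Bigl(\sum_j\pm\Ad(h_j)Z+O(|Z|^2)\Bigr).
\]
Rescale by $e^{-s}$, let $Z$ realize the minimum in $c(s)$, and use
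\eqref{eq:length}. We find $s_0\ge\log(1/\eta)$ such that, for
$s\ge s_0$,
\begin{equation}\label{eq:directions}
 \text{every $Y$ with $|Y|=e^{-s}$ has an approximation $Y'$ with }
 \ell(\exp Y')\le Cc(s).
\end{equation}

\emph{Scales.} Let $s,t\ge s_0$, and apply \eqref{eq:directions} to
$e^{-s}E$ and $e^{-t}E'$. The commutator of the two resulting group
elements has logarithm $e^{-s-t}([E,E']+O(\eta))$, with an implied
constant depending only on $G$. So for some fixed $C_1\ge1$,
\begin{equation}\label{eq:scales}
 c(s+t)\le C_1\bigl(c(s)+c(t)\bigr)\qquad(s,t\ge s_0).
\end{equation}

\emph{Induction.} Add to $S$ lifts of the set that
Lemma~\ref{lem:pigeon} gives for $\Gamma_H$. By
Lemmas~\ref{lem:pigeon} and~\ref{lem:separation}, there is
$\kappa>1$ such that, for every large $r$, some $t\in[r/\kappa,r]$ has
$c(t)\le C\sigma\sqrt r$. Here only $t$ depends on $F$. Use this with
$r:=s/(8C_1^2)$ for $s\ge s_1$, where $s_1$ is large enough to ensure
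also $t\ge s_0$. Write $s=jt+t'$ with $t\le t'<2t$. Then
$1\le j\le8\kappa C_1^2$ and $t'\le s/(4C_1^2)$. Boundedly many
applications of \eqref{eq:scales} give $c(jt)\le C\sigma\sqrt s$, and
one more gives
\[
 \frac{c(s)}{\sqrt s}\le C\sigma+\frac{C_1c(t')}{\sqrt s}
 \le C\sigma+\frac12\,\frac{c(t')}{\sqrt{t'}}.
\]
Finally, use density to enlarge $S$ so that each $Y$ with
$e^{-s_1}\le|Y|\le\eta$ has an approximation $Y'$ with
$\exp Y'\in S_H$. This proves the proposition for those $Y$, and gives
$c\le2\sigma$ on $[s_0,s_1]$. Iterating the last display yields
$c(s)\le C\sigma\sqrt s$ for all $s\ge s_0$, so \eqref{eq:directions}
handles the remaining $Y$.
\end{proof}

\subsection{From small elements to strong ergodicity}

Stabilizers enter through the following identity. If $\gamma\in G_x$,
then
\begin{equation}\label{eq:stab}
 h\gamma_Hx=\gamma_{H'}^{-1}hx\qquad\text{for all }h\in H.
\end{equation}
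It turns Proposition~\ref{prop:log} into a bound for derivatives along
$H$ in terms of displacement along $H'$. The set $W$ below is where
the constants of that proposition are too large.

\begin{lemma}[Spreading the exceptional set]\label{lem:transfer}
For every $\eta$ there are a Borel set $W\subset X$ with
$\mu(W)\le C_0\eta$ and a constant $C$ such that, for every $f$ and
every integer $k\ge2$,
\begin{equation}\label{eq:transfer}
 \cE(Pf)\le Ck\,\|(1-P^2)f\|_2^2
 +C_0\int_X(\eta+P^k\one_W)\,Vf\,d\mu.
\end{equation}
\end{lemma}

\begin{proof}
Put $u:=Pf$. For $h\in H$, the Cartan decomposition gives
$\|u(h\,\cdot)-u\|_2\le C_0\log\|h\|\,\|\nabla u\|_2$. Since
$[\mathfrak h,\mathfrak h]=\mathfrak h$, first derivatives are linear
combinations of second derivatives. Hence
$\int V_Hu\,d\mu\le C_0\|\nabla^2u\|_2^2$. As
$1-P^2\le\sum_H(1-P_H^2)$, it suffices to bound
$\|\nabla^2Pf\|_2^2$ by the right side of \eqref{eq:transfer} for each
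$H$, and to take the union of the sets $W$. Fix $H$ and put
\[
 w:=P_{H'}^k\nabla Pf,\qquad M:=P_{H'}^kVf,\qquad
 D:=V_{H'}\bigl(P_{H'}^k\nabla P_Hf\bigr).
\]

For $j=1,2$, the operator $\nabla^jP_H$ is a convolution along $H$, so
it commutes with $J:=(1-P_{H'}^2)^{1/2}$. By \eqref{eq:smooth},
\[
 \|J\nabla^jP_Hf\|_2^2\le C_0\langle(1-P_H^2)(1-P_{H'}^2)f,f\rangle
 \le C_0\|(1-P^2)f\|_2^2.
\]
Using also $1-P_{H'}^{2k}\le kJ^2$, we get
\begin{equation}\label{eq:mixed}
 \int_XD\,d\mu\le C_0\|(1-P^2)f\|_2^2,\qquad
 \|\nabla^2Pf\|_2^2\le\|\nabla w\|_2^2+C_0k\|(1-P^2)f\|_2^2.
\end{equation}
It remains to bound $\|\nabla w\|_2^2$. Fix a compact identity
neighborhood $\Omega\subset H$. For $h\in\Omega$ and $q$ in a compact
set $Q\subset H'$, \eqref{eq:smooth} and Jensen's inequality give
\begin{equation}\label{eq:pointwise}
 |\nabla w(hx)|^2+|\nabla^2w(hx)|^2\le C_0M(x),\qquad
 |w(qx)-w(x)|^2\le C_QD(x).
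\end{equation}
\smallbreak

Let $U_r$ be the set of $x$ for which the conclusion of
Proposition~\ref{prop:log} holds for $G_x$, with $C\le r$ and with
$\|\gamma_{H'}\|\le r$ for all $\gamma\in S$. These sets increase to a
conull set. Fix $r$ such that $U_r$ has outer measure at least
$1-\eta$, and let $W$ be the complement of a Borel hull of $U_r$. An
inequality between Borel functions that holds on $U_r$ then holds
almost everywhere outside $W$.

Let $x\in U_r$ and $g\in H$, and put $F(h):=w(ghx)$. By
\eqref{eq:stab} and \eqref{eq:pointwise},
\[
 \max_{\gamma\in S}\ell(\gamma_H)^2\le C\int_HD(ghx)\,dm_H(h).
\]
Apply Proposition~\ref{prop:log} to $Y_i:=\eta E_i/\|g\|$, where
$(E_i)$ is an orthonormal basis of $\mathfrak h$. Note that
$\log(1/|Y_i|)\le C\log\|g\|$. For $h\in\Omega$, the vector
$\Ad(gh)Y_i'$ has norm at most $C_0\eta$ and is within $C_0\eta^2$ of
$\Ad(gh)Y_i$. Taylor's formula and \eqref{eq:pointwise} therefore give
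\[
 \bigl|F(h\exp Y_i')-F(h)-\nabla w(ghx)\Ad(gh)Y_i\bigr|
 \le C_0\eta^2M(ghx)^{1/2}.
\]
Put $\varphi_g:=|\nabla w\circ\Ad(g)|^2/\|g\|^2$. Since
$\Ad(h)^{-1}$ is bounded on $\Omega$, it follows that
\[
 \varphi_g(ghx)\le C_0\eta^{-2}\sum_i|F(h\exp Y_i')-F(h)|^2
 +C_0\eta^2M(ghx).
\]
For $x\in W$ we use the trivial bound $\varphi_g\le C_0M$ instead.
Integrating in $h$, we obtain for almost every $x\in X$
\begin{equation}\label{eq:one-g}
 \int_\Omega\varphi_g(ghx)\,dm_H(h)
 \le\int_H\Bigl(C\log\|g\|\,D(ghx)
 +C_0\bigl(\eta+\one_W(x)\bigr)M(ghx)\Bigr)dm_H(h).
\end{equation}
\smallbreak

Now integrate over $x\sim\mu$ and $g\sim m_H^{*(k-1)}$. The mean of
$\log\|g\|$ is at most $C_0k$, and $P_H^kM=P^kVf$. So the right side
of \eqref{eq:one-g} contributes at most
\[
 Ck\int_XD\,d\mu+C_0\int_X(\eta+P^k\one_W)\,Vf\,d\mu.
\]
For the left side, irreducibility of $\Ad$ and compactness give
\[
 \int_H\frac{|\lambda(\Ad(a)Z)|^2}{\|a\|^2}\,dm_H(a)
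 \ge c_0|\lambda|^2|Z|^2
 \qquad(\lambda\in\mathfrak h^*,\ Z\in\mathfrak h).
\]
Write $g=ag'$ with $a\sim m_H$ independent of $g'$, and apply this to
the rows of $\nabla w$ and the columns of $\Ad(g')$. We find
$\mathbb E\varphi_g\ge c_0|\nabla w|^2$. So the left side of
\eqref{eq:one-g} contributes at least
$c_0m_H(\Omega)\|\nabla w\|_2^2$, and \eqref{eq:mixed} finishes the
proof.
\end{proof}

We sum this estimate along the random walk.

\begin{proposition}[Strong ergodicity]\label{prop:strong}
As $N\to\infty$,
\begin{equation}\label{eq:strong}
 \sup_{|f|\le1}\|P^Nf-\mu(f)\|_2\longrightarrow0.
\end{equation}
\end{proposition}

\begin{proof}
For each single $f$, ergodicity and the spectral theorem give
$f_n:=P^nf\to\mu(f)$ in $L^2$. If $|f|\le1$, then
\[
 \sum_n\cE(f_n)\le1,\qquad \sum_nn\|(1-P^2)f_n\|_2^2\le1,
\]
the second because $\sum_nn(1-\lambda^2)^2\lambda^{2n}\le1$ on
$[0,1]$. Fix $\eta$ and integers $R\ge1$, $N\ge2R$. Put
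$b_n:=P^{\lfloor n/R\rfloor}\one_W-\mu(W)$. Apply \eqref{eq:transfer}
to $f_n$ with $k=\lfloor n/R\rfloor$, and sum over $n\ge N$. The left
sides telescope, and we obtain
\begin{equation}\label{eq:summed}
 \|f_{N+1}-\mu(f)\|_2^2\le\frac CR+C_0\eta
 +C_0\sum_{n\ge N}\langle b_n,Vf_n\rangle.
\end{equation}

Since $Vf_n=P|f_n|^2-|f_{n+1}|^2$, summation by parts gives
\[
 \sum_{n=N}^{N'}\langle b_n,Vf_n\rangle
 =\langle Pb_N,|f_N|^2\rangle-\langle b_{N'},|f_{N'+1}|^2\rangle
 +\sum_{n=N+1}^{N'}\langle Pb_n-b_{n-1},|f_n|^2\rangle.
\]
Each of the first two terms is at most $\|b_N\|_2$ in absolute value.
In the last sum, $b_{n-1}-Pb_n=(1-P^j)b_{n-1}$ with $j=1$ or $2$. As
$0\le1-P^j\le1-P^2$ and $\cE(|f_n|^2)\le4\cE(f_n)$, Cauchy--Schwarz
bounds the $n$-th term by $2\cE(b_{n-1})^{1/2}\cE(f_n)^{1/2}$. Each
exponent $\lfloor n/R\rfloor$ occurs at most $R$ times, so
$\sum_{n\ge N}\cE(b_n)\le R\|b_N\|_2^2$. Thus \eqref{eq:summed}
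becomes
\[
 \|f_{N+1}-\mu(f)\|_2^2\le\frac CR+C_0\eta+C_0\sqrt R\,\|b_N\|_2.
\]
The right side does not depend on $f$. Choose first $\eta$, which
fixes $C$ and $W$, then $R$, and then let $N\to\infty$.
\end{proof}

\subsection{The Liouville property and the end of the proof}
\label{sec:liouville}

Let $p_n^x$ be the law of $gx$ for $g\sim m_G^{*n}$. For a signed
measure $\nu$ on $X$, write
$\|\nu\|_{\mathrm{TV}}:=\sup|\nu(\psi)|$, the supremum being over real
functions with $|\psi|\le1$.

\begin{lemma}[The orbits are Liouville]\label{lem:liouville}
For every $g\in G$ we have
$\int_X\|p_n^{gx}-p_n^x\|_{\mathrm{TV}}\,d\mu(x)\to0$.
\end{lemma}

\begin{proof}
The elements with this property form a subgroup, so we may assume
$g\in H$. Fix $\eta$. By density, there are a compact set
$Q\subset H'$ and a Borel set $W$ with $\mu(W)\le\eta$ such that each
$y\notin W$ is fixed by some $\gamma$ with $\gamma_{H'}^{-1}\in Q$ and
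$\gamma_H=\exp(Y)g$, $|Y|\le\eta$.

Let $|\psi|\le1$ and put $\psi_j:=P_{H'}^jP_H^n\psi$, so that
$|\nabla\psi_j|\le C_0$. By \eqref{eq:stab} and \eqref{eq:smooth}, for
$1\le j\le n$ and all $y$,
\[
 |\psi_j(gy)-\psi_j(y)|\le C_0\eta+C\bigl(V_{H'}\psi_{j-1}(y)\bigr)^{1/2}
 +2\cdot\one_W(y).
\]
Apply $P_{H'}^{n-j}$, which commutes with $g$, and average over $j$.
We have the telescoping sum
\[
 \sum_{j=1}^nP_{H'}^{n-j}V_{H'}\psi_{j-1}
 =P_{H'}^n(\psi_0^2)-\psi_n^2\le1,
\]
so Jensen's inequality gives
\[
 |P^n\psi(gx)-P^n\psi(x)|\le C_0\eta+\frac C{\sqrt n}
 +\frac2n\sum_{j=1}^nP_{H'}^{n-j}\one_W(x).
\]
The right side is independent of $\psi$, and its integral is at most
$(C_0+2)\eta+C/\sqrt n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Choose $N$ so that the supremum in \eqref{eq:strong} is at most $1/4$.
By Lemma~\ref{lem:liouville} and dominated convergence, choose $n$
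with
\[
 \iint\|p_n^{gx}-p_n^x\|_{\mathrm{TV}}\,d\mu(x)\,dm_G^{*N}(g)\le\frac1{16}.
\]
For a finite Borel partition $\mathcal A$ of $X$, put
$f(x):=\bigl(p_n^x(A)^{1/2}\bigr)_{A\in\mathcal A}$. Then $|f|=1$ and
$|f(x)-f(y)|^2\le\|p_n^x-p_n^y\|_{\mathrm{TV}}$. Hence
$\|P^Nf-f\|_2\le1/4$, so $\|f-\mu(f)\|_2\le1/2$ and
\begin{equation}\label{eq:overlap}
 \iint\langle f(x),f(y)\rangle\,d\mu(x)\,d\mu(y)=|\mu(f)|^2\ge\frac14.
\end{equation}
Let $\mathcal A$ run through a refining sequence that generates the
Borel sets. If $x$ and $y$ lie in different orbits, then $p_n^x$ and
$p_n^y$ are mutually singular. Given $\varepsilon>0$, some union $B$
of atoms then eventually has $p_n^x(X\setminus B)\le\varepsilon$ and
$p_n^y(B)\le\varepsilon$, whence
$\langle f(x),f(y)\rangle\le2\sqrt\varepsilon$. So if all orbits were
null, the left side of \eqref{eq:overlap} would tend to zero.

Some orbit therefore has positive measure, and it is conull by
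ergodicity. For $x$ in this orbit, $G/G_x$ carries an invariant
probability measure, so the discrete group $G_x$ is a lattice.
\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

Two standard observations will be used for both theorems. First, if a
group $\Gamma$ acts on $X$ and $Z<\Gamma$ is finite and central, then
$\Gamma/Z$ acts on $X/Z$ with stabilizers $\Gamma_xZ/Z$. This lets us
assume that $G$ is center-free.

Second, if a random closed subgroup of a subproduct $L$ has a
conjugation invariant law, then its Lie algebra is almost surely an
ideal. This is Furstenberg's proof of Borel density
\cite{Furstenberg}: orbits of a unipotent one-parameter group in a
Grassmannian converge, so by Poincar\'e recurrence almost every point
is fixed, and finitely many such groups generate $L$.

\subsection{The case of lattices}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
By \cite{SZ} and the first observation, we may assume that $G$ is
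center-free with at least two simple factors. By ergodicity, we may
assume that $\Gamma_x\ne\{1\}$ almost surely. The irreducible lattice
$\Gamma$ projects densely to each proper subproduct $L$. Thus
$\Gamma\cap L$ is discrete and normal in $L$, hence trivial. So every
$\gamma\ne1$ in $\Gamma$ has a nontrivial component in each simple
factor.

Fix a proper subproduct $L$. We claim that the closure $\Lambda_x$ of
the projection of $\Gamma_x$ to $L$ is almost surely $L$. Its law
$\nu$ on the Chabauty space is invariant under $\Gamma_L$, hence under
$L$. So its Lie algebra is almost surely an ideal.

Let $\gamma\in\Gamma\setminus\{1\}$, $a:=\gamma_L$ and
$A:=\{\Lambda:a\in\Lambda\}$. In any simple ideal of $\mathfrak l$,
pick $Y$ with $\Ad(a)Y\ne Y$. Continuity of the action on $L^1(\nu)$
gives $\nu(A\setminus\exp(tY)A)\to0$ as $t\to0$. By Fatou's lemma,
almost every $\Lambda\in A$ therefore contains
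\[
 \exp(tY)\,a\exp(-tY)\,a^{-1}=\exp\bigl(t(Y-\Ad(a)Y)+O(t^2)\bigr)
\]
for infinitely many $t=1/n$. As $\Lambda$ is closed, its Lie algebra
contains $Y-\Ad(a)Y$. This Lie algebra is then an ideal meeting every
simple ideal nontrivially, so $\Lambda=L$. Countably many such sets
$A$ cover a $\nu$-conull set, and the claim follows.

The induced action $G\curvearrowright G\times_\Gamma X$ is ergodic and
probability preserving, with stabilizers $g\Gamma_xg^{-1}$. By
Theorem~\ref{thm:criterion}, almost every $\Gamma_x$ is a lattice in
$G$, and so has finite index in $\Gamma$.
\end{proof}

\subsection{The case of irreducible actions}\label{sec:irreducible}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
We may assume that $G$ is center-free. (If $X/Z(G)$ is a point, then
$\mu$ has finite support, which is a single fixed point because $G$ is
connected and ergodic.) The Lie algebra of $G_x$ is almost surely an
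ideal, and this ideal is constant by ergodicity. If it is nonzero,
some simple factor acts both trivially and ergodically, so $\mu$ is
carried by a fixed point. Assume from now on that $G_x$ is almost
surely discrete.

For a proper subproduct $L$, the closure of the projection of $G_x$ to
$L$ does not change when $x$ is moved by the other factors. It is
therefore almost surely a fixed closed normal subgroup of $L$, that
is, a subproduct. Suppose that it omits a simple factor $H$ of $L$.
Then $H$ centralizes $G_x$, so $x\mapsto G_x$ is $H$-invariant and
hence almost surely constant. Its value is discrete and normal in $G$,
thus trivial. If no factor is omitted for any $L$, then
Theorem~\ref{thm:criterion} applies.
\end{proof}

\subsection{The criterion of Machado and Yifrach}

Theorem~3 of \cite{MY} concerns $G=H\times H'$, with $H$ simple and
$H'$ semisimple, both connected, with finite center and without
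compact factors. Both act ergodically, the stabilizers are discrete
with dense projections to $H$ and $H'$, and the projections to $H$
have local spectral gap. The last condition says that, for a compact
identity neighborhood $B\subset H$ with normalized Haar measure
$\beta$, and for almost every $x$, there are a finite set
$S_x\subset G_x$ and $C_x>0$ with
\[
 \iint|F(h)-F(h')|^2\,d\beta(h)\,d\beta(h')
 \le C_x\sum_{\gamma\in S_x}\int|F(h\gamma_H)-F(h)|^2\,d\beta(h)
 \quad\text{for all }F.
\]
The conclusion is that the stabilizers are lattices. For simple $H'$
this is contained in Theorem~\ref{thm:criterion}. We now derive it in
general.

We may again divide by the center. Section~\ref{sec:liouville} used
only ergodicity, discreteness, density in each simple factor and
\eqref{eq:strong}. So it suffices to show that
$u_n:=P^nf_n-\mu(f_n)$ tends to zero in $L^2$ whenever $|f_n|\le1$.
Put $D_n:=V_{H'}(P_HP^{n-1}f_n)$, so that
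$\int D_n\,d\mu\le\cE(P^{n-1}f_n)\le1/n$.

As in \cite{MY}, we use the Howe--Moore theorem: matrix coefficients
of $L^2_0(X)$ vanish at infinity on $H$. If $(a_t)$ is a nontrivial
split one-parameter subgroup of $H$, then $a_tha_t^{-1}\to\infty$ for
almost every $h\in H$. We can therefore choose $g_n\in H$ so that
\[
 v_n(x):=\iint|u_n(g_nhx)-u_n(g_nh'x)|^2\,d\beta(h)\,d\beta(h')
\]
satisfies $\int v_n\,d\mu\ge\|u_n\|_2^2$. On the other hand, local
spectral gap, \eqref{eq:stab} and \eqref{eq:smooth} give
$v_n(x)\le C'_x\int D_n(g_nhx)\,d\beta(h)$ with $C'_x<\infty$. The
last integral tends to zero in $L^1(\mu)$, so every subsequence of
$(v_n)$ has a further subsequence tending to zero almost everywhere.
Since $v_n\le4$, we conclude that $\|u_n\|_2\to0$.\qed

\end{document}
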